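# Complete Calabi–Yau metrics on the complement of three or more divisors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a Fano manifold of dimension $n$, and let $D$ be a simple normal crossing anticanonical divisor with $k<n$ proportional components. We prove that $X\setminus D$ carries a complete Ricci-flat Kähler metric. This was known for $k=1$ (Tian–Yau) and $k=2$ (Collins–Li). Following Hein, we model the metric on a fibration with small Ricci-flat fibres over a large base. The fibres are noncompact, and the base is an algebraic torus.

## 1. Introduction

Let $X$ be a Fano manifold of dimension $n$ and $D\in|-K_X|$. The complement $M=X\setminus D$ has a holomorphic volume form $\Omega$ with polar divisor $D$. The problem of finding a complete Ricci-flat Kähler metric on $M$ goes back to Yau's 1978 ICM address [Y3]. When $D=D_1+\dots+D_k$ has simple normal crossings, it is called the *Tian–Yau problem* [CL]. The previous results are as follows.

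* Tian and Yau [TY] solved the case $k=1$.
* Hein [H] treated singular anticanonical fibres of rational elliptic surfaces, which are not Fano.
* Collins and Li [CL] solved the case $k=2$, $n\ge3$, with $D_1,D_2$ proportional. They proposed an inductive programme for all $k<n$.
* For $3\le k<n$ proportional components, Collins, Tong and Yau [CTY] found a homogeneous solution of the real Monge–Ampère equation expected to describe the generic part of the end. That equation and its non-Archimedean counterpart are studied further in [CF, CFT1, CFT2, W]. These works do not construct metrics on $M$.

To my knowledge, existence has remained open for every pair with $3\le k<n$ proportional components. An example is the complement of a hyperplane and two quadrics in $\mathbb P^4$. We settle all these cases.

**Theorem 1.** *Let $X$ be a projective manifold of dimension $n$ and $L$ an ample line bundle. Let $D=D_1+\dots+D_k\in|-K_X|$ have simple normal crossings, with $D_i\in|d_iL|$ and $2\le k\le n-1$. Then $M=X\setminus D$ has a complete, $\partial\bar\partial$-exact Kähler metric $\omega$ with*
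$$\omega^n=(\sqrt{-1})^{n^2}\,\Omega\wedge\bar\Omega .$$
*In particular $\omega$ is Ricci-flat. Its curvature and all covariant derivatives of its curvature are bounded, and*
$$\operatorname{Vol}B(o,R)\asymp R^{\,k+\frac{n-k}{n-k+2}}\qquad(R\to\infty).$$

**Corollary 2.** *Let $X$ be a Fano manifold of Picard rank one and dimension $n\ge3$, and let $D$ be any simple normal crossing anticanonical divisor. Then $X\setminus D$ has a complete Ricci-flat Kähler metric, except possibly in two cases: $X=\mathbb P^n$ and $D$ is a quadric plus $n-1$ hyperplanes, or $X$ is a quadric and $D$ consists of $n$ hyperplane sections.*

The metrics are new even for $k=2$: their volume growth exponent is $3-2/n$, while that of the Collins–Li metric is $4n/(n+2)$. In general they do not have the homogeneous asymptotics proposed in [CL, CTY]. We make no claim about the existence of metrics with those asymptotics, about non-proportional components, or about the two exceptions in Corollary 2.

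**Method.** Hein's idea, building on [GW], is to abandon separation of variables near $D$ and use a fibration instead. One puts Ricci-flat metrics on the fibres and absorbs the gluing errors with a large form from the base.

Here the ratios of powers of the defining sections of the $D_i$ map $M$ to $(\mathbb C^*)^{k-1}$. Far from a union of walls in the base, the fibres look locally like Tian–Yau spaces. We make the base nearly flat and the fibres small. The real Monge–Ampère equation of [CL] then becomes a small perturbation of an explicit problem on a half-space, which we solve with estimates in Section 3. Section 4 glues in the Tian–Yau fibres.

The resulting metric has an error of order one along the walls, which are noncompact when $k\ge3$. Because $k<n$, the error set has effective codimension greater than two. A barrier therefore absorbs it (Section 5). No induction on $k$ and no model for the singular fibres is needed.

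Several other ingredients have precedents. The Legendre transform is the generalized Gibbons–Hawking ansatz [PP]. The half-space model appears in [JS], and the heat-kernel formula for its linearization follows [CS, ST]. Noncompact Ricci-flat fibres are used in [Li], and barriers that decay away from a noncompact set in [J].

## 2. Set-up and quoted results

Put
$$m=n-k\ge1,\qquad r=k-1,\qquad \alpha=\frac{m+2}{m+1},\qquad a=\frac m{m+2}\in(0,1),$$
so that $2/\alpha=1+a$. Write $dd^c=\sqrt{-1}\partial\bar\partial$, and $[\theta]=\sqrt{-1}\,\theta\wedge\bar\theta$ for a $(1,0)$-form $\theta$. For a Kähler metric, $\Delta=\operatorname{tr}dd^c$ and $|\theta|^2=\operatorname{tr}[\theta]$. Let $\langle s\rangle=(1+s^2)^{1/2}$. Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$.

Let $Z=\bigcap_jD_j$ and $Y_i=\bigcap_{j\ne i}D_j$. By adjunction and connectedness of ample divisors, $Z$ is connected of dimension $m$ with trivial canonical bundle. Likewise $Y_i$ is a Fano manifold of dimension $m+1$, and $Z\in|-K_{Y_i}|$.

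A Kähler potential on a submanifold extends to a Kähler potential on $X$ [CGZ, Prop. 2.1]. By Yau's theorem [Y2], $L$ therefore has a Hermitian metric whose curvature form $\omega_X$ is Kähler and restricts to a Ricci-flat metric $\omega_Z$ on $Z$. Let $S_i$ define $D_i$, and put
$$t_i=-d_i^{-1}\log|S_i|^2,\qquad\text{so that}\quad dd^ct_i=\omega_X\ \text{ on }M .$$

**Log charts.** Cover $X$ by finitely many polydisc charts, each extending to a larger one, of the following kind. Each $D_j$ either misses the larger chart or is the coordinate hyperplane $z_j=S_j/e^{d_j}=0$, where $e$ is a local frame of $L$. The *log coordinates* are these $\log z_j$ together with the remaining coordinates $w$.

We write $O_l(b)$ for a function or form whose derivatives of order at most $l$ in log coordinates are $O(b)$. The exponent $-\infty$ means every negative power.

Let $T(t)=((m+1)t)^\alpha/(m+2)$. Then $(T')^{m+1}=(m+1)t$ and $(T')^mT''=1$.

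**Theorem A** ([TY], with the decay estimate of [H]; see [HSVZ, §3]). *There are $\phi_i\in C^\infty(Y_i\setminus Z)$ and $c_i\in\mathbb R$ such that $dd^c\phi_i$ is Kähler, its volume form is a constant multiple of $\Omega_i\wedge\bar\Omega_i$ with $\Omega_i=\operatorname{Res}_{Y_i}\Omega$, and*
$$\phi_i=T(t_i+c_i)+O_\infty(t_i^{-\infty})\qquad(t_i\to\infty).$$

The references give decay $O(e^{-c\sqrt{t_i}})$ for all derivatives with respect to $dd^cT(t_i)$. This implies the stated form, since that metric, its inverse and its derivatives are polynomially bounded in log coordinates. We rescale each $S_i$ so that $c_i=0$.

A Kähler metric has *bounded geometry* if every point is the image of $0$ under a local biholomorphism from a fixed ball in $\mathbb C^n$, with the pulled-back metrics uniformly Euclidean and uniformly bounded in every $C^l$. Such a metric is complete.

**Theorem B** ([CY]; see also [H, §3.2]). *Let $\omega_0$ have bounded geometry, and let $f$ be bounded with all derivatives. For each $\kappa\in(0,1]$ there is $\psi_\kappa$, bounded with all derivatives, such that $\omega_0+dd^c\psi_\kappa\asymp\omega_0$ and*
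$$(\omega_0+dd^c\psi_\kappa)^n=e^{f+\kappa\psi_\kappa}\omega_0^n .$$
*If $\sup|\psi_\kappa|$ is bounded independently of $\kappa$, then so are all derivatives and the equivalence constants.*

We also use the Omori–Yau maximum principle [Y1]: on a complete manifold with Ricci curvature bounded below, a bounded smooth function $v$ with $\Delta v\ge\kappa v$, $\kappa>0$, satisfies $v\le0$.

**Base and fibre variables.** Put $x=t_k$, $y_i=t_k-t_i$, and $y=(y_1,\dots,y_r)$. Note that $y_k=0$. The $y_i$ are pluriharmonic. For a real symmetric matrix $A$, put
$$\beta_A=\sum A_{ij}\sqrt{-1}\,\partial y_i\wedge\bar\partial y_j,\qquad\beta=\beta_I .$$

The *walls* are the hyperplanes $\{y_i=y_j\}\subset\mathbb R^r$, $1\le i<j\le k$. Let $\ell_\nu$ be unit linear forms defining them, and put
$$\delta(y)=1+\min_\nu|\ell_\nu(y)| .$$
Let $F$ be the convolution of $\max(y_1,\dots,y_k)$ with an even mollifier supported in the unit ball. Its derivatives of positive order are bounded, and $F=y_i$ on the *chamber* $\mathcal C_i=\{y_i=\max_jy_j,\ \delta>2\}$. Put
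$$s=x-F(y),\qquad\rho=\delta(y)+\langle s\rangle^{\alpha/2}.$$
Then $s=\min_jt_j+O(1)$. So $s$ is bounded below, and $s\to\infty$ exactly as one approaches $Z$.

The form $\omega_b=\omega_X+[\partial x]+\beta$ is comparable to $\omega_X+\sum[\partial t_j]$ and to $\omega_X+[\partial s]+\beta$. It extends to a smooth Hermitian metric on $T_X(-\log D)$, so it is uniformly Euclidean in log coordinates. The forms $\omega_X,\partial x,\partial y_i,\partial s$ are $O_\infty(1)$. Moreover
$$\operatorname{tr}_{\omega_b}\omega_X\ge c\ \text{ on }M,\qquad \omega_X+\beta\ge c(s_1)\,\omega_b\ \text{ on }\{s\le s_1\}.\tag{2.1}$$
The first bound holds because $\omega_X$ has rank at least $m\ge1$ on $T_X(-\log D)$. For the second, at each point some $t_j$ is bounded, so $[\partial t_j]\le C\omega_X$ there, and $\partial x=\partial t_j+\partial y_j$.

## 3. A Monge–Ampère equation on a half-space

On $\{p\ge0\}\times\mathbb R^r$ put
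$$\sigma=\frac{2p^{(m+2)/2}}{m+2},\qquad\varrho=\sigma+\delta(y),\qquad \mathcal L=p^{-m}\partial_p^2+\Delta_y=\partial_\sigma^2+\frac a\sigma\partial_\sigma+\Delta_y .$$
Constants in this section are independent of $\varepsilon$ unless stated otherwise.

**Proposition 3.** *For small $\varepsilon>0$ there is $W\in C^\infty([0,\infty)\times\mathbb R^r)$ with*
$$W_{pp}+p^m\det D_y^2W=0,\qquad W_p(0,y)=-\varepsilon F(y).\tag{3.1}$$
*The functions $H=D_y^2W-I$, $J=\det(I+H)$ and $J_0=J|_{p=0}$ satisfy:*

*(a) $|D_y^lH|\le C\varepsilon\varrho^{-a-l}$ for $0\le l\le4$.*

*(b) $|\partial_p^jD_y^l(J-J_0)|\le C\varepsilon(1+p)^C\delta^{-2-a}$ for $j+l\le2$.*

*(c) For fixed $\varepsilon$, every $D_y^lH$ is bounded, and every $\partial_\sigma^jD_y^lH$ is bounded on $\{\sigma\ge\sigma_0\}$ for each $\sigma_0>0$.*

*Proof.* **Step 1: the heat semigroup.** The Neumann semigroup $e^{t\mathcal L}$ is the product of the Gaussian semigroup in $y$ and the Bessel semigroup in $\sigma$. The kernel of the latter, relative to $d\sigma'$, is the probability density
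$$B_t(\sigma,\sigma')=\frac{\sigma'^{\,a}(\sigma\sigma')^{(1-a)/2}}{2t}\,e^{-(\sigma^2+\sigma'^2)/4t}\,I_{(a-1)/2}\Big(\frac{\sigma\sigma'}{2t}\Big).$$
It is smooth in $\sigma^2$, so $\partial_pe^{t\mathcal L}f=0$ at $p=0$.

The Bessel function $I_{(a-1)/2}(z)$ is $O(z^{(a-1)/2})$ for $z\le1$ and $O(z^{-1/2}e^z)$ for $z\ge1$. In the second range, $\sigma'/\sigma\le2+2(\sigma-\sigma')^2/t$. Hence
$$B_t(\sigma,\sigma')\le Ct^{-1/2}e^{-(\sigma-\sigma')^2/8t}.$$

We have $\varrho^{-a}\le\sum_\nu|\ell_\nu|^{-a}$. Since $a<1$, a Gaussian average of $|\ell_\nu|^{-a}$ at scale $\sqrt t$ is $O(t^{-a/2})$. So if $|f|\le\varrho^{-a}$ and $f$ vanishes on the open ball of radius $R'\ge0$ about $(\sigma,y)$, then
$$|D_y^le^{t\mathcal L}f(\sigma,y)|\le C_l\,t^{-(l+a)/2}e^{-R'^2/16t}.\tag{3.2}$$

**Step 2: a singular integral.** Let $\mathfrak B$ be the space of functions with $D_y^lf$ continuous for $l\le4$ and with finite norm
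$$\|f\|=\sum_{l\le4}\sup\varrho^{a+l}|D_y^lf|+\sup_{0<|y-y'|\le\varrho(\sigma,y)/2}\varrho(\sigma,y)^{a+9/2}\,\frac{|D_y^4f(\sigma,y)-D_y^4f(\sigma,y')|}{|y-y'|^{1/2}} .$$
It is a Banach space on which multiplication is bounded. We use the same notation for symmetric matrices with entries in $\mathfrak B$. We claim that
$$Kf=\int_0^\infty D_y^2e^{t\mathcal L}f\,dt$$
is bounded on $\mathfrak B$.

Let $\|f\|=1$. Fix a point and let $R$ be the value of $\varrho$ there. Write $f=f_1+f_2$, where $f_1$ is $f$ times a standard cutoff equal to $1$ within distance $R/4$ of the point and supported within distance $R/2$. We estimate $Kf$ within distance $R/8$.

By (3.2), the $y$-derivatives of order $l\le5$ of
$$\int_{R^2}^\infty D_y^2e^{t\mathcal L}f\,dt+\int_0^{R^2}D_y^2e^{t\mathcal L}f_2\,dt$$
are $O(R^{-a-l})$. For $l=0$ this uses $a>0$.

For the remaining term let $g=D_y^lf_1$, $l\le4$. Its $C^{1/2}$ seminorm in $y$ is $O(R^{-a-l-1/2})$, uniformly in $\sigma$. Derivatives of the Gaussian have integral zero, and $B_t$ is a probability density. Therefore
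$$|D_y^je^{t\mathcal L}g|\le Ct^{1/4-j/2}R^{-a-l-1/2}\qquad(j=2,3).$$
Integrating the case $j=2$ over $(0,R^2)$ gives $O(R^{-a-l})$. For the Hölder quotient at separation $h\le R/8$, use $j=2$ for $t\le h^2$ and $j=3$ for $t\ge h^2$. This bounds the quotient by $CR^{-a-l-1/2}$. Separations between $R/8$ and $R/2$ are covered by the supremum bounds. Continuity follows from dominated convergence, and the claim is proved.

Now suppose all $D_y^lf$ lie in $\mathfrak B$. Integrate the heat equation over $t_0\le t\le t_1$, integrate twice in $p$, and let $t_0\to0$, $t_1\to\infty$. This gives
$$(Kf)_{pp}=-p^m(\Delta_yKf+D_y^2f),\qquad(Kf)_p|_{p=0}=0.\tag{3.3}$$

**Step 3: the linear solution.** Put
$$H^{\rm lin}=c_m\int_0^\infty t^{-(1+a)/2}e^{-\sigma^2/4t}\,e^{t\Delta_y}D^2F\,dt.\tag{3.4}$$
The matrix $D^2F$ has bounded derivatives and is supported within distance $1$ of the walls. Hence
$$|D^le^{t\Delta_y}D^2F|\le C_l(1+t)^{-(1+l)/2}e^{-c\delta^2/(1+t)}.$$
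Since $0<a<1$, the integral converges and $|D_y^lH^{\rm lin}|\le C_l\varrho^{-a-l}$ for all $l$. Thus every $D_y^lH^{\rm lin}$ lies in $\mathfrak B$.

The integrand solves the heat equation, so $\mathcal LH^{\rm lin}=0$ for $\sigma>0$. The function $-\partial_p\big(t^{-(1+a)/2}e^{-\sigma^2/4t}\big)$ is a positive multiple of $\sigma^{1+a}t^{-(3+a)/2}e^{-\sigma^2/4t}$. Its integral in $t$ is independent of $\sigma$, and it concentrates at $t=0$ as $\sigma\to0$. So for a suitable $c_m>0$ we have $H^{\rm lin}_p|_{p=0}=-D^2F$.

**Step 4: the nonlinear equation.** Let $N(H)=\det(I+H)-1-\operatorname{tr}H$. The polynomial map $H\mapsto H-KN(H)$ on $\mathfrak B$ has derivative the identity at $0$. By the inverse function theorem,
$$H=\varepsilon H^{\rm lin}+KN(H)$$
has a unique small solution, and $\|H\|\le C\varepsilon$. This gives the bound in (a).

Translations in $y$ act locally boundedly on $\mathfrak B$ and commute with $K$ and $N$. By Step 3 and Taylor's formula, the translates of $H^{\rm lin}$ depend smoothly on the translation vector. By uniqueness and smoothness of the local inverse, so do the translates of $H$. Hence every $D_y^lH$ lies in $\mathfrak B$.

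Both $H^{\rm lin}$ and $KN(H)$ are limits of Hessians in $y$, so $\partial_lH_{ij}$ is totally symmetric. Consequently $\Delta_yH=D_y^2\operatorname{tr}H$, and $I+H(0,y)=D^2W_0(y)$ for some smooth $W_0$. By (3.3) and Step 3,
$$H(p,y)=H(0,y)-\varepsilon pD^2F-\int_0^p(p-p')p'^m\,D_y^2J(p',y)\,dp'.\tag{3.5}$$
Iterating this identity shows that $H$ is smooth up to $p=0$. Define
$$W=W_0(y)-\varepsilon pF(y)-\int_0^p(p-p')p'^mJ(p',y)\,dp'.$$
Then (3.5) says $D_y^2W=I+H$, so (3.1) holds.

By (a), $|D_y^lJ|\le C\varepsilon\delta^{-2-a}$ for $2\le l\le4$. Also $D^2F=0$ where $\delta>2$. Thus (3.5) gives the bound (b) for $H-H|_{p=0}$, and hence for $J-J_0$.

Finally, $H_{\sigma\sigma}+a\sigma^{-1}H_\sigma=-D_y^2J$. Interpolation on unit intervals bounds $H_\sigma$ and $H_{\sigma\sigma}$ on $\{\sigma\ge\sigma_0\}$, and likewise their $y$-derivatives. Differentiating the equation repeatedly gives (c). ∎

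**The Legendre transform.** For $s>0$ define $p(s,y)$ and $q(s,y)$ by
$$\varepsilon s=\int_0^pp'^mJ\,dp',\qquad q=\int_0^pp'^{m+1}J\,dp'.\tag{3.6}$$
Let $x=s+F(y)$, $u(x,y)=W_0(y)+q$ and $V=p^mJ=-W_{pp}$. Then $\varepsilon x=-W_p$ and $u=W+\varepsilon xp$. Differentiation gives
$$u_x=\varepsilon p,\qquad D^2u=V\,dp^2+\sum W_{ij}\,dy_i\,dy_j,\tag{3.7}$$
$$V\,dp=\varepsilon\,ds-A_0\cdot dy,\qquad dq=pV\,dp+A_1\cdot dy,\tag{3.8}$$
where $A_j=\int_0^pp'^{m+j}D_yJ\,dp'$. Since $J=1+O(\varepsilon)$ and $|D_yJ|\le C\varepsilon/\sigma$,
$$|A_0|\le C\varepsilon\sqrt V,\qquad|A_1|\le C\varepsilon\sqrt q,\qquad p^2V=(m+2+O(\varepsilon))\,q.\tag{3.9}$$

Put $\lambda(y)=J_0^{-1/(m+1)}$ and $E(s,y)=q-\varepsilon^\alpha\lambda\,T(s)$.

**Lemma 4.** *For $s\ge1$ and $j+l\le2$, we have $|\partial_s^jD_y^lE|\le C\varepsilon^{\alpha+1}s^C\delta^{-2-a}$.*

*Proof.* Let $\hat J(\xi,y)=J(\varepsilon^{1/(m+1)}\xi,y)$ and $J_\theta=J_0+\theta(\hat J-J_0)$ for $\theta\in[0,1]$. Define $\xi_\theta$ and $q_\theta$ by
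$$s=\int_0^{\xi_\theta}\xi^mJ_\theta\,d\xi,\qquad q_\theta=\varepsilon^\alpha\int_0^{\xi_\theta}\xi^{m+1}J_\theta\,d\xi .$$
Then $q_1=q$, $q_0=\varepsilon^\alpha\lambda T$, and
$$\partial_\theta q_\theta=\varepsilon^\alpha\int_0^{\xi_\theta}(\xi-\xi_\theta)\,\xi^m(\hat J-J_0)\,d\xi .$$
For $s\ge1$ we have $\xi_\theta\asymp s^{1/(m+1)}$. By implicit differentiation and Proposition 3(a),(b), its derivatives of order at most two are $O(s^C)$. Apply Proposition 3(b) to the last integral and integrate in $\theta$. ∎

## 4. The background metric

Define the Hermitian form
$$\omega_*=\langle s\rangle^{\alpha-1}\omega_X+\langle s\rangle^{\alpha-2}[\partial s]+\beta .$$

**Proposition 5.** *There are a $dd^c$-exact Kähler metric $\omega_0$ on $M$, a positive constant multiple $\mu$ of $(\sqrt{-1})^{n^2}\Omega\wedge\bar\Omega$, and smooth functions $P_\nu\ge1$, one for each wall, with the following properties. Here $f=\log(\mu/\omega_0^n)$, and norms and $\Delta$ refer to $\omega_0$.*

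*(i) $\omega_0\asymp\omega_*$, the metric $\omega_0$ has bounded geometry, and $f$ is bounded with all derivatives.*

*(ii) $|f|\le C\rho^{-2-a/2}$.*

*(iii) On $M$ we have $\min_\nu P_\nu\asymp\rho^2$, $|dd^cP_\nu|\le C$ and $|\partial P_\nu|^2\le CP_\nu$. For some $\rho_0$,*
$$\Delta P_\nu\ge4+\tfrac{3a}2,\qquad|\partial P_\nu|^2\le\big(4+\tfrac a2\big)P_\nu\qquad\text{on }\{\rho\ge\rho_0\}.$$

*Proof.* **Step 1: definition.** Choose a smooth convex $g:\mathbb R\to\mathbb R$ with $g'>0$ and $g=T$ on $[1,\infty)$. By Theorem A, $h_i=\phi_i-g(t_i)$ is $O_\infty(\langle t_i\rangle^{-\infty})$ on $Y_i\setminus Z$.

In a log chart meeting $Y_i$, let $\pi$ be the projection to $Y_i$ that sets $z_j=0$ for $j\ne i$. Patch the functions $h_i\circ\pi$ with a partition of unity on $X$ near $Y_i$. This gives a function $\tilde h_i=O_\infty(\langle t_i\rangle^{-\infty})$ on $M$.

Over $\mathcal C_i$ we have $s=t_i$ and $t_j\ge s+\delta-1$ for $j\ne i$. So points with $\delta$ large are near $Y_i$, with $|z_j|=O(e^{-c\delta})$ for $j\neq i$. At such points, a smooth function on the chart that vanishes on $Y_i$ is $O_\infty(e^{-c\delta})$.

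This applies to $t_i-t_i\circ\pi$. It also applies to the difference of two projections $\pi,\pi'$ written in log coordinates of $Y_i$, because $(z_i\circ\pi')/(z_i\circ\pi)$ is holomorphic, nowhere zero, and equal to $1$ on $Y_i$. Hence, over $\mathcal C_i$ and for large $\delta$,
$$g(s)+\tilde h_i=\phi_i\circ\pi+O_2(\langle s\rangle e^{-c\delta}).\tag{4.1}$$

The pull-back by $\pi$ of a log coframe of $Y_i$, together with $\partial y_1,\dots,\partial y_r$, is a log coframe of $X$ near $Y_i$. Indeed, along $Y_i$ the form $\partial(y_i-y_j)=\partial t_j-\partial t_i$ equals $-d_j^{-1}d\log z_j$ modulo the pulled-back forms. We call this the *split coframe*.

For a constant $\delta_1\ge3$, choose cutoffs $\chi_i(y)\in[0,1]$ supported in $\mathcal C_i\cap\{\delta\ge\delta_1\}$ and equal to $1$ on $\mathcal C_i\cap\{\delta\ge\delta_1+2\}$, with derivative bounds independent of $\delta_1$. Define
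$$\tau=g(s)+\sum_i\chi_i\tilde h_i,\qquad\tilde q=\varepsilon^\alpha\lambda\tau+\chi(s)E,\qquad\omega_0=dd^c\big(W_0(y)+\tilde q\big).$$
For $s\ge2$ we have
$$\tilde q=q+\varepsilon^\alpha\lambda\sum_i\chi_i\tilde h_i.\tag{4.2}$$

**Step 2: positivity.** By (3.7), on $\{s>0\}$,
$$\omega_{\rm mod}:=dd^cu=\varepsilon p\,\omega_X+V[\partial p]+\beta_{I+H}.\tag{4.3}$$
By (3.6), (3.8) and (3.9), this lies between $1-C\varepsilon$ and $1+C\varepsilon$ times
$$\varepsilon^\alpha\big(T'(s)\,\omega_X+T''(s)[\partial s]\big)+\beta .$$
In particular $\omega_{\rm mod}\ge c\varepsilon^\alpha s^{-1}\omega_b$ for $s\ge2$. By (4.2), $|\omega_0-\omega_{\rm mod}|_{\omega_{\rm mod}}=O(s^{-\infty})$, uniformly in $\varepsilon$ and $\delta_1$. Fix $s_1\ge2$, independent of both, so that this is at most $\frac12$ on $\{s\ge s_1\}$.

Now work on $\{s\le s_1\}$. Since $dd^cs=\omega_X-\beta_{D^2F}$, (2.1) gives
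$$dd^cg(s)\ge c\,\omega_b-C\beta .$$
Over $\mathcal C_i$, for large $\delta$, the projection $\pi$ takes values in a compact subset of $Y_i\setminus Z$. The split coframe then shows $\pi^*dd^c\phi_i+\beta\ge c\,\omega_b$. By (4.1), we can fix $\delta_1$ so large that
$$dd^c(g(s)+\tilde h_i)\ge c\,\omega_b-\beta\quad\text{over }\operatorname{supp}\chi_i .$$
The form $dd^c\tau$ is a convex combination of these two Hessians, plus bounded terms involving derivatives of $\chi_i(y)$. Each such term contains a factor $\partial y_j$ or $\bar\partial y_j$. By Cauchy–Schwarz, $dd^c\tau\ge c\,\omega_b-C\beta$.

Since $\lambda=1+O_2(\varepsilon)$, Lemma 4 now gives
$$\omega_0\ge\tfrac12\beta+\varepsilon^\alpha(c\,\omega_b-C\beta)-C\varepsilon^{\alpha+1}\omega_b\ge\tfrac c2\,\varepsilon^\alpha\omega_b$$
for small $\varepsilon$. Thus $\omega_0$ is Kähler on $M$.

From now on constants may depend on $\varepsilon$, except those implicit in the symbol $O(\varepsilon)$. The bounds above give $\omega_0\asymp\omega_*$.

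**Step 3: large $s$.** In a log chart meeting $Z$, pull $\omega_Z$ back by $(z,w)\mapsto w$. Then $\omega_X=\omega_Z+O(e^{-cs})$ in log coordinates. Hence
$$\omega_0=\omega'+O(s^{-\infty}),\qquad\omega'=\varepsilon p\,\omega_Z+V[\partial p]+\beta_{I+H}.$$
The form $\omega'$ is block diagonal in the coframe $(dw,\partial p,\partial y)$. Using (3.8) and $V=p^mJ$,
$$\omega'^{\,n}=\varepsilon^{m+2}\frac{n!}{m!\,r!}\,\omega_Z^m\wedge[\partial x]\wedge\beta^r .$$
The form $\omega_Z^m$ is a constant multiple of the volume form of $\operatorname{Res}_Z\Omega$. Also $\partial x\wedge\partial y_1\wedge\dots\wedge\partial y_r=\pm\partial t_1\wedge\dots\wedge\partial t_k$. So $\omega'^{\,n}=(1+O(e^{-cs}))\mu$ for a constant multiple $\mu$ of $(\sqrt{-1})^{n^2}\Omega\wedge\bar\Omega$. This defines $\mu$. On sets where $s$ is bounded, $f$ is bounded because $\omega_0\asymp\omega_b$. Therefore
$$f=O(\langle s\rangle^{-\infty})\quad\text{on }M.\tag{4.4}$$

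The block form, with (3.8), (3.9) and (4.2), also gives a constant $s_2$ such that on $\{s\ge s_2\}$
$$\big(\langle\partial y_i,\partial y_j\rangle\big)=I+O(\varepsilon),\qquad|\partial\tilde q|^2=(m+2+O(\varepsilon))\,\tilde q,\qquad|\langle\partial\tilde q,\partial y_j\rangle|=O(\varepsilon)\sqrt{\tilde q}.\tag{4.5}$$

**Step 4: large $\delta$.** Over $\mathcal C_i$, for large $\delta$, (4.1) and Lemma 4 give
$$\tilde q=\varepsilon^\alpha\lambda(y)\,\phi_i\circ\pi+O_2(\langle s\rangle^C\delta^{-2-a}).$$
By Proposition 3(a), $D\lambda=O(\delta^{-1-a})$ and $D^2\lambda=O(\delta^{-2-a})$. So the matrix of $\omega_0$ in the split coframe is
$$\begin{pmatrix}\varepsilon^\alpha\lambda\,dd^c\phi_i&O(\langle s\rangle^C\delta^{-1-a})\\ O(\langle s\rangle^C\delta^{-1-a})&D^2W_0\end{pmatrix}+O(\langle s\rangle^C\delta^{-2-a}).\tag{4.6}$$
The off-diagonal blocks enter the determinant at least quadratically, and $\lambda^{m+1}\det D^2W_0=1$. Thus
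$$\omega_0^n=\varepsilon^{m+2}\binom nr\pi^*(dd^c\phi_i)^{m+1}\wedge\beta^r+O(\langle s\rangle^C\delta^{-2-a})\,\mu .$$

The quotient $(\pi^*\Omega_i\wedge\partial y_1\wedge\dots\wedge\partial y_r)/\Omega$ is holomorphic on the chart. By the definition of the residue, it restricts to a nonzero constant on $Y_i$, the same in every chart. Theorem A therefore gives a constant $b_i$ with
$$\omega_0^n/\mu=b_i+O(\langle s\rangle^C\delta^{-2-a}).$$
Comparing with (4.4) along points with $s\to\infty$ and $\delta\ge e^s$ shows $b_i=1$. As $f$ is bounded, we obtain
$$|f|\le C\langle s\rangle^{C_1}\delta^{-2-a}\quad\text{on }M,\tag{4.7}$$
with some $C_1\ge1$.

Put $\theta=a/(2C_1)$. Where $\langle s\rangle\le\delta^\theta$, we have $\rho\le2\delta$, and (4.7) gives (ii). Elsewhere $\rho$ is bounded by a constant times a power of $\langle s\rangle$, and (4.4) gives (ii).

**Step 5: the functions $P_\nu$.** Put
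$$Q=\frac4{m+2}\,\tilde q+C_0,\qquad P_\nu=Q+\ell_\nu(y)^2,$$
with $C_0>0$ so large that $Q\ge1$. Then $Q\asymp\langle s\rangle^\alpha$, so $\min_\nu P_\nu\asymp\rho^2$. The other two global bounds in (iii) follow from $dd^c\tilde q=\omega_0-\beta_{D^2W_0}$, from (4.5), and from the boundedness of $|\partial\tilde q|$ on $\{s\le s_2\}$.

The Gram matrix of the $\partial y_j$ is $I+O(\varepsilon)$ on $\{s\ge s_2\}$ by (4.5). By (4.6), the same holds on $\{s\le s_2\}$ once $\delta$ is large. So for large $\rho$,
$$\Delta P_\nu=\frac4{m+2}(n-r)+2+O(\varepsilon)=4+2a+O(\varepsilon).$$

On $\{s\ge s_2\}$, (4.5) gives $|\partial P_\nu|^2\le(4+O(\varepsilon))P_\nu$. On $\{s\le s_2\}$ the same bound holds for large $\delta$, because $|\partial Q|$ is bounded and $|\ell_\nu|\ge\delta-1$. We now fix $\varepsilon$ small enough that (iii) holds.

**Step 6: bounded geometry.** Where $s$ is bounded, $\omega_0\asymp\omega_b$ and $\omega_0=O_\infty(1)$ by Proposition 3(c). So log coordinates supply the required charts.

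Now let $o$ be a point with $s_o$ large; a subscript $o$ denotes the value there. In a log chart write $|e|^2=e^{-\Phi(z,w)}$. Then
$$x=\Phi+2\operatorname{Re}\zeta_0,\qquad y=2\operatorname{Re}\zeta,$$
where $(\zeta_0,\zeta)\in\mathbb C^{1+r}$ is an invertible linear function of the $\log z_j$.

Obtain $\hat\Phi$ from $\Phi$ by subtracting the first-order Taylor polynomial of $\Phi(0,\cdot)$ at $w_o$, and then a constant so that $\hat\Phi(o)=0$. Then $x-x_o=\hat\Phi+2\operatorname{Re}\zeta_0'$, where $\zeta_0'$ vanishes at $o$ and differs from $\zeta_0$ by an affine holomorphic function of $w$. Use the holomorphic coordinates
$$\hat w=p_o^{1/2}(w-w_o),\qquad\hat\zeta=\zeta-\zeta(o),\qquad\hat\zeta_0=p_o^{-m/2}\big(\varepsilon\zeta_0'+W_{py}(o)\cdot\hat\zeta\big).$$
Since $W_{py}=-\varepsilon DF-A_0=O(p^{m/2})$, the inverse of this affine change has linear part of norm $O(p_o^{m/2})=O(s_o^{1/2})$. The unit ball therefore maps into a region where $s\asymp s_o$. On this ball, $O_\infty(s^{-\infty})$ terms are small with all derivatives, and $p_o\hat\Phi$ is uniformly bounded with all derivatives.

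Let $\hat W(\hat p,y)$ be $W(p_o+p_o^{-m/2}\hat p,y)$ minus its affine part and its mixed quadratic term at $(0,y_o)$. By Proposition 3(c), the functions
$$\hat W_{\hat p\hat p}=-(p/p_o)^mJ,\qquad D_y^2\hat W=I+H$$
are uniformly bounded with all derivatives on a fixed ball. Every third derivative of $\hat W$ is a derivative of one of these. Hence $\hat W$ is uniformly bounded with all derivatives.

Put $\hat x=-\hat W_{\hat p}$ and $\hat u=\hat W+\hat p\hat x$. By the implicit function theorem, $\hat u$ is a function of $(\hat x,y)$ with uniform bounds on a fixed ball. Substitution gives
$$\hat x=2\operatorname{Re}\hat\zeta_0+\varepsilon p_o^{-m/2}\hat\Phi,\qquad u=\hat u+\varepsilon p_ox+(\text{affine in }y).$$
So $\omega_{\rm mod}=dd^c(\hat u+\varepsilon p_o\hat\Phi)$ is uniformly bounded with all derivatives in the new coordinates. By (4.3), its value at $o$ is
$$\varepsilon p_o\,\omega_Z+J^{-1}[d\hat\zeta_0]+\beta_{I+H}+O(s_o^{-\infty}).$$
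This is uniformly positive, so $\omega_{\rm mod}$ is uniformly Euclidean on a smaller fixed ball. Since $\omega_0-\omega_{\rm mod}=O_\infty(s^{-\infty})$, the metric $\omega_0$ has bounded geometry.

In each of these charts, $f+\log\det\omega_0$ is bounded and pluriharmonic. Hence all derivatives of $f$ are bounded. ∎

## 5. A barrier

The function $f$ need not tend to zero at infinity, since $\{\rho\le C\}$ is noncompact for $k\ge3$. The following barrier takes the place of the weighted Sobolev inequality in [TY, H]. Put $\gamma=a/10$.

**Proposition 6.** *There is a smooth function $G$ on $M$ with*
$$-C\rho^{-2\gamma}\le G\le0,\qquad\omega_0+dd^cG\ge\tfrac12\omega_0,\qquad\log\frac{(\omega_0+dd^cG)^n}{\omega_0^n}\ge|f| .$$

*Proof.* We choose parameters $\eta,\rho_1,\Lambda,R$ in this order. Until the last paragraph, constants $c,C$ are independent of them. Put
$$v_\nu=(1+P_\nu/R^2)^{-1-\gamma},\qquad v=\sum_\nu v_\nu,\qquad G_1=-\eta R^{2+2\gamma}\sum_\nu(R^2+P_\nu)^{-\gamma}.$$
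Then $v\le C$ and
$$dd^cG_1=\eta\gamma\sum_\nu v_\nu\Big(dd^cP_\nu-(1+\gamma)\frac{[\partial P_\nu]}{R^2+P_\nu}\Big).$$
Since $(1+\gamma)(4+a/2)\le4+a$, Proposition 5(iii) gives
$$|dd^cG_1|\le C\eta v\ \text{ on }M,\qquad\Delta G_1\ge\tfrac12a\gamma\eta v\ \text{ on }\{\rho\ge\rho_0\}.\tag{5.1}$$

Next we add volume where $\rho$ is bounded. Put
$$\chi_R=1-\prod_\nu\chi(P_\nu/R^2),\qquad s_R=x-RF(y/R),\qquad G_2=\Lambda\chi_Rs_R .$$
We have $|\partial\chi_R|\le C/R$ and $|dd^c\chi_R|\le C/R^2$. On $\operatorname{supp}\chi_R$ some $P_\nu$ is at most $2R^2$, so $v\ge c$ and $\rho\le CR$ there.

We have $|s|\le\rho^{1+a}$. From $\omega_0\asymp\omega_*$ we get $|\partial y_j|\le C$ and $|\partial s|\le C\langle s\rangle^{1-\alpha/2}\le C\rho^a$. Also $|F(y)-RF(y/R)|\le CR$ for $R\ge1$, because $F$ differs from a $1$-homogeneous function by a bounded amount. Hence on $\operatorname{supp}\chi_R$,
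$$|s_R|\le CR^{1+a},\qquad|\partial s_R|\le CR^a,\qquad|dd^cs_R-\omega_X|\le C/R .$$
It follows that
$$|dd^cG_2-\Lambda\chi_R\,\omega_X|\le C\Lambda R^{a-1}v.\tag{5.2}$$

Let $G=G_1+G_2$, and write $dd^cG=\Lambda\chi_R\,\omega_X+\Theta$. We will require $\Lambda R^{a-1}\le\eta^2$. Then (5.1) and (5.2) give $|\Theta|\le C\eta v$ on $M$, and $\operatorname{tr}\Theta\ge(\frac12a\gamma\eta-C\eta^2)v$ on $\{\rho\ge\rho_0\}$.

*Choice of $\eta$.* Fix $\eta$ so small that $|\Theta|\le\frac12$ on $M$ and, on $\{\rho\ge\rho_0\}$,
$$\log\frac{(\omega_0+dd^cG)^n}{\omega_0^n}\ge\log\frac{(\omega_0+\Theta)^n}{\omega_0^n}\ge\operatorname{tr}\Theta-|\Theta|^2\ge\tfrac14a\gamma\eta v .$$

*Choice of $\rho_1$.* If $\rho\ge\rho_1$ and $R\ge\rho_1$, then $v\ge c(\rho_1/\rho)^{2+2\gamma}$. By Proposition 5(ii), $|f|\le C\rho^{-2-2\gamma}$. So we can fix $\rho_1\ge\rho_0$ such that $\frac14a\gamma\eta v\ge|f|$ on $\{\rho\ge\rho_1\}$ for every $R\ge\rho_1$.

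*Choice of $\Lambda$.* On $\{\rho\le\rho_1\}$ the function $s$ is bounded, so $\operatorname{tr}_{\omega_0}\omega_X\ge c_1>0$ by (2.1). Wherever $\chi_R=1$ in this set,
$$(\omega_0+dd^cG)^n\ge\big(\tfrac12\omega_0+\Lambda\omega_X\big)^n\ge2^{-n}(1+2\Lambda c_1)\,\omega_0^n .$$
Fix $\Lambda$ so that $2^{-n}(1+2\Lambda c_1)\ge e^{\sup|f|}$.

*Choice of $R$.* Since $a<1$, we can take $R\ge\rho_1$ so large that $\Lambda R^{a-1}\le\eta^2$ and $\chi_R=1$ on $\{\rho\le\rho_1\}$. On $\operatorname{supp}\chi_R$ we have $G_1\le-c\eta R^2$ and $|G_2|\le C\Lambda R^{1+a}$, so $G\le0$ after enlarging $R$. With all parameters fixed, $G\ge-C\rho^{-2\gamma}$ follows from $\min_\nu P_\nu\asymp\rho^2$. ∎

## 6. Proofs of Theorem 1 and Corollary 2

**Existence.** By Proposition 5(i), Theorem B applies to $\omega_0$ and $f$. Write $\psi=\psi_\kappa$, $\omega_\psi=\omega_0+dd^c\psi$ and $\omega_G=\omega_0+dd^cG$. For positive forms $\omega_1,\omega_2$ we have $\log(\omega_2^n/\omega_1^n)\le\operatorname{tr}_{\omega_1}(\omega_2-\omega_1)$. Together with Proposition 6, this gives
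$$\Delta_{\omega_0}(\psi+G)\ge f+\kappa\psi+|f|\ge\kappa(\psi+G),$$
$$\Delta_{\omega_\psi}(G-\psi)\ge\log\frac{\omega_G^n}{\omega_\psi^n}\ge|f|-f-\kappa\psi\ge\kappa(G-\psi).$$
Both $\omega_0$ and $\omega_\psi$ are complete with bounded curvature, and $\psi$ and $G$ are bounded. The maximum principle yields
$$|\psi_\kappa|\le-G\le C\rho^{-2\gamma},$$
independently of $\kappa$.

By Theorem B, a sequence $\psi_\kappa$ with $\kappa\to0$ converges in $C^\infty_{\rm loc}$ to a function $\psi_0$ that is bounded with all derivatives. The metric $\omega=\omega_0+dd^c\psi_0$ satisfies $\omega\asymp\omega_0$ and $\omega^n=e^f\omega_0^n=\mu$. It is $dd^c$-exact and has bounded geometry, so it is complete with bounded curvature derivatives. A constant rescaling gives the normalization in Theorem 1.

**Volume growth.** We have $\omega\asymp\omega_*$. Let $U_R=\{|y|\le R,\ s\le R^{1+a}\}$. The functions $y$ and $\langle s\rangle^{\alpha/2}$ are Lipschitz, so $B(o,cR)\subset U_R$ for large $R$.

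Conversely, take a point of $U_R$. If $s$ is large, use the coordinates of Step 6 and decrease $\operatorname{Re}\zeta_0$ with $w$ and $\zeta$ fixed. Along this path $y$ is constant and the $\omega_X$-speed is exponentially small in $s$. So we reach a fixed level of $s$ after length
$$O\Big(\int_1^{R^{1+a}}s^{\alpha/2-1}\,ds\Big)=O(R).$$
At that point all $t_j$ are $O(R)$. Now increase each $|z_j|$ to a fixed size inside a log chart. This keeps $s$ bounded, takes length $O(R)$, and ends in a fixed compact subset of $M$. Thus $U_R\subset B(o,CR)$.

In a chart meeting $Z$, the measure $\mu$ is comparable to $ds\,dy$ times a finite measure in the remaining variables. These charts contribute $\asymp R^r\cdot R^{1+a}$ to $\mu(U_R)$. In the other charts $s$ is bounded and at most $r$ divisors are present, so they contribute $O(R^r)$. Hence $\operatorname{Vol}B(o,R)\asymp R^{k+a}$. This proves Theorem 1. ∎

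**Proof of Corollary 2.** Here $\operatorname{Pic}X=\mathbb ZL$ with $L$ ample, so $D_i\in|d_iL|$. The case $k=1$ is [TY], and $2\le k\le n-1$ is Theorem 1.

If $k\ge n$, the Fano index $\sum d_i$ is at least $n$. By Kobayashi–Ochiai [KO], either the index is $n+1$ and $X=\mathbb P^n$, or it is $n$ and $X$ is a quadric. If $k=n+1$, then $M=(\mathbb C^*)^n$, which has a complete flat Kähler metric. If $k=n$, we are in one of the two listed cases. ∎

**Remark.** For $k=n$ one has $a=0$. The integral (3.4) then diverges logarithmically and the barrier $G_1$ is lost, so the method does not extend to that case.

## References

[CS] L. Caffarelli, L. Silvestre, *An extension problem related to the fractional Laplacian*, Comm. PDE 32 (2007).

[CY] S.-Y. Cheng, S.-T. Yau, *On the existence of a complete Kähler metric on non-compact complex manifolds and the regularity of Fefferman's equation*, Comm. Pure Appl. Math. 33 (1980).

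[CF] T. Collins, B. Firester, *On a general class of free boundary Monge–Ampère equations*, arXiv:2508.05551.

[CFT1] T. Collins, B. Firester, F. Tong, *Homogeneous optimal transport maps between oblique cones*, arXiv:2511.01692.

[CFT2] T. Collins, B. Firester, F. Tong, *Optimal regularity of optimal transport and degenerations of convex cones*, arXiv:2609.37847.

[CL] T. Collins, Y. Li, *Complete Calabi–Yau metrics in the complement of two divisors*, Duke Math. J. 173 (2024).

[CTY] T. Collins, F. Tong, S.-T. Yau, *A free boundary Monge–Ampère equation and applications to complete Calabi–Yau metrics*, arXiv:2402.10111.

[CGZ] D. Coman, V. Guedj, A. Zeriahi, *Extension of plurisubharmonic functions with growth control*, J. Reine Angew. Math. 676 (2013).

[GW] M. Gross, P. M. H. Wilson, *Large complex structure limits of K3 surfaces*, J. Differential Geom. 55 (2000).

[H] H.-J. Hein, *Complete Calabi–Yau metrics from $\mathbb P^2\#9\bar{\mathbb P}^2$*, arXiv:1003.2646; published as *Gravitational instantons from rational elliptic surfaces*, J. Amer. Math. Soc. 25 (2012). Section numbers refer to the preprint.

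[HSVZ] H.-J. Hein, S. Sun, J. Viaclovsky, R. Zhang, *Nilpotent structures and collapsing Ricci-flat metrics on the K3 surface*, J. Amer. Math. Soc. 35 (2022).

[JS] Y. Jhaveri, O. Savin, *On the regularity of optimal transports between degenerate densities*, Arch. Ration. Mech. Anal. 245 (2022).

[J] D. Joyce, *Quasi-ALE metrics with holonomy SU(m) and Sp(m)*, Ann. Global Anal. Geom. 19 (2001).

[KO] S. Kobayashi, T. Ochiai, *Characterizations of complex projective spaces and hyperquadrics*, J. Math. Kyoto Univ. 13 (1973).

[Li] Y. Li, *A new complete Calabi–Yau metric on $\mathbb C^3$*, Invent. Math. 217 (2019).

[PP] H. Pedersen, Y. S. Poon, *Hamiltonian constructions of Kähler–Einstein metrics and Kähler metrics of constant scalar curvature*, Comm. Math. Phys. 136 (1991).

[ST] P. Stinga, J. Torrea, *Extension problem and Harnack's inequality for some fractional operators*, Comm. PDE 35 (2010).

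[TY] G. Tian, S.-T. Yau, *Complete Kähler manifolds with zero Ricci curvature I*, J. Amer. Math. Soc. 3 (1990).

[W] Y. Wang, *Non-Archimedean Calabi–Yau potentials on certain affine varieties*, arXiv:2510.21677.

[Y1] S.-T. Yau, *Harmonic functions on complete Riemannian manifolds*, Comm. Pure Appl. Math. 28 (1975).

[Y2] S.-T. Yau, *On the Ricci curvature of a compact Kähler manifold and the complex Monge–Ampère equation I*, Comm. Pure Appl. Math. 31 (1978).

[Y3] S.-T. Yau, *The role of partial differential equations in differential geometry*, Proc. ICM Helsinki 1978.
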